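\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\vol}{vol}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lk}{\mathfrak{k}}
\newcommand{\Ll}{\mathfrak{l}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lp}{\mathfrak{p}}
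\newcommand{\Ls}{\mathfrak{s}}
\newcommand{\Lu}{\mathfrak{u}}
\newcommand{\Lz}{\mathfrak{z}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[The Auslander conjecture and rapid decay]{The generalized Auslander conjecture
for orthogonal holonomy with rapid decay}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study groups acting properly discontinuously and cocompactly by affine
transformations on a simply connected nilpotent Lie group $N$. The generalized Auslander
conjecture predicts that they are virtually polycyclic. We prove this under two assumptions:
the Lie algebra of $N$ is a sum of irreducible orthogonal modules for the non-compact
semisimple part of the Zariski closure, and the semisimple holonomy has rapid decay.
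The dimension, the real rank and the unipotent radical are arbitrary. The main step is a sharp
bound for the cohomological dimension of a discrete subgroup of $O(p,q)$ in terms of its
growth. It is derived from an inequality for Clifford matrices.
\end{abstract}

\maketitle

\section{Introduction}

Simply transitive affine actions of a Lie group on a nilpotent Lie group $N$ give rise to
post-Lie algebra structures on a pair of Lie algebras $(\Lg,\Ln)$. Burde and Dekimpe
\cite[Theorem 4.2]{BD} showed that such a structure cannot exist if $\Lg$ is semisimple and
$\Ln$ is solvable. The corresponding question for discrete groups is much harder. Auslander's
conjecture \cite{AUS} says that a group acting properly discontinuously and cocompactly on
$\R^n$ by affine maps is virtually polycyclic. Burde, Dekimpe and Deschamps \cite{BDD}
conjectured the same for subgroups of $\Aff(N)=N\rtimes\Aut(N)$, and proved it for
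$\dim N\le 5$. In both cases one has to exclude a semisimple part in the Zariski closure.

The classical conjecture was proved by Fried and Goldman \cite{FG} in dimension $3$, and by
Abels, Margulis and Soifer \cite{AMS6} up to dimension $6$. For linear part in $O(p,q)$ it
holds if $q\le 2$, see \cite{GK}, \cite{AMS2}. Tomanov \cite{TOM} proved the generalized
conjecture when all simple factors of the Zariski closure have real rank at most $1$.
Orthogonal groups of higher rank are a genuine difficulty. For odd $p$ there are properly
discontinuous affine groups with linear part Zariski dense in $\SO(p+1,p)$, see \cite{AMS1},
so that these cannot be excluded by properness alone.

We prove the generalized conjecture without any bound on the dimension or the rank, and without
any condition on the unipotent radical, under two assumptions. The first is that the non-compact
semisimple part of the Zariski closure acts on $\Ln$ by orthogonal irreducible modules. The second
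is that the semisimple holonomy has the rapid decay property, or only its subexponential version.
The precise statement is Theorem \ref{main}. This falls short of the full conjecture. We explain
in Example \ref{cusp} and Remark \ref{limits} why the method needs both assumptions.

In section $2$ we show that the cohomological dimension of the holonomy of a counterexample
exceeds the number of non-zero weights of the tangent module. The reductions used there are
standard, compare \cite{FG}, \cite{TOM}. In section $3$ we show that proper discontinuity limits
the growth of the holonomy. The argument is a packing estimate for random walks, in the spirit of
Ruelle's entropy inequality \cite{RUE}. In section $4$ we prove a matrix inequality, which was
suggested by the inequality of Gill and Massar \cite{GM} in quantum estimation. In section $5$ we
use it to bound the cohomological dimension by the number of non-zero weights. Bounding dimension
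by growth goes back to Kapovich \cite{KAP}, and doing so by Morse theory for the logarithm of a
Patterson--Sullivan mass is due to Connell, McReynolds and Wang \cite{CMW}. What is needed here
is the exact constant in higher rank, and this is what section $4$ provides. The results are
combined in section $6$.

\section{NIL-affine crystallographic groups}

Let $N$ be a connected and simply connected nilpotent Lie group with Lie algebra $\Ln$. An action
is called {\it crystallographic} if it is properly discontinuous and cocompact. A subgroup of
$\Aff(N)$ acting crystallographically on $N$ is called a {\it NIL-affine crystallographic group}.

By an {\it algebraic Lie group} we mean the identity component, in the usual topology, of the
group of real points of a linear algebraic group over $\R$. Such a group has a Levi
decomposition $G=U\rtimes L$ with $U$ unipotent and $L$ reductive. We denote by $l(g)$ the
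$L$-component of $g\in G$, and by $\Ls$ the sum of the non-compact simple ideals of $\Ll$.

\begin{defi}
A {\it model} is a triple $(G,X,\Ga)$, where $G=U\rtimes L$ is an algebraic Lie group,
$X=G/U_0L=U/U_0$ for a connected closed subgroup $U_0\le U$ normalized by $L$, and $\Ga$ is a
Zariski dense subgroup of $G$ acting crystallographically on $X$. The $L$-module
$V=\Lu/\Lu_0$ is called the {\it tangent module}. The model is {\it reduced} if $\Ga\cap U=1$
and $\Ll$ acts faithfully on $V$.
\end{defi}

The group $\Ga$ of a model is discrete and finitely generated. By Selberg's lemma it is
virtually torsion-free, and so are its linear quotients.

\begin{lem}\label{coord}
For every model there is a decomposition of $L$-modules $V=V_1\oplus\cdots\oplus V_r$ and an
identification $X=V$, such that each $g\in G$ acts by
\begin{equation}\label{triang}
(gx)_i=l(g)x_i+P_{g,i}(x_1,\ldots,x_{i-1})
\end{equation}
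with polynomial maps $P_{g,i}$. For $g\in L$ these polynomials are zero.
\end{lem}

\begin{proof}
Let $\Lu=\Lu^1\supseteq\cdots\supseteq\Lu^{r+1}=0$ be the lower central series. Choose an
$L$-invariant complement $V_i$ of $\Lu^{i+1}+(\Lu_0\cap\Lu^i)$ in $\Lu^i$. The projection
$U/U^{i+1}U_0\ra U/U^iU_0$ is a principal bundle for the vector group $V_i$. The principal
action commutes with $U$, because $U^i/U^{i+1}$ is central in $U/U^{i+1}$. By induction on $i$ the map
\[
(x_1,\ldots,x_r)\mapsto\exp(x_r)\cdots\exp(x_1)U_0
\]
is an $L$-equivariant polynomial diffeomorphism, and in these coordinates an element of $U$
adds to $x_i$ a polynomial in $x_1,\ldots,x_{i-1}$.
\end{proof}

In particular $g$ has the constant Jacobian $\det l(g)$.

\begin{prop}\label{reduce}
Let $\Ga_0\le\Aff(N)$ be crystallographic, and let $G_0$ be the identity component of its Zariski
closure. Then $(G_0,N,\Ga_0\cap G_0)$ is a model with tangent module $\Ln$. There is a reduced
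model $(G,X,\Ga)$ such that $G$ is a quotient of $G_0$, the group $\Ga$ is the image of
$\Ga_0\cap G_0$, the kernel of $\Ga_0\cap G_0\ra\Ga$ is virtually polycyclic, and $V$ is a
quotient module of $\Ln$.
\end{prop}

\begin{proof}
Write $G_0=U\rtimes L$. By the conjugacy of maximal reductive subgroups \cite{MO2} we may assume
that $L\le\Aut(N)$. The orbit $G_0e=Ue$ is closed, since $U$ is unipotent. It has the form $U/U_0$
with $U_0$ connected and normalized by $L$. A torsion-free subgroup of finite index in $\Ga_0$ acts
crystallographically on both contractible manifolds $Ue$ and $N$. Hence they have the same
dimension, and $Ue=N$. This shows the first claim.

Now let $(G,X,\Ga)$ be any model. Suppose that $\Lambda=\Ga\cap U$ is non-trivial. It is a finitely
generated nilpotent group, and a cocompact lattice in its Zariski closure $U_1$, which is normal
in $G$. Write $U_1=\Lambda F$ with $F$ compact. If $B\subseteq X$ is compact and
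$\ga B\cap U_1B\neq\emptyset$, then $\ga B\cap\Lambda FB\ne\emptyset$, so that $\ga$ lies in one of
finitely many cosets of $\Lambda$. Therefore $(G/U_1,\,U/U_1U_0,\,\Ga/\Lambda)$ is a model.

Suppose next that $\Ll$ does not act faithfully on $V$. By Lemma \ref{coord} the kernel of the
algebraic action of $G$ on $X$ has positive dimension. It meets $\Ga$ in a finite group, and
dividing by it gives again a model.

Both steps lower $\dim G$, replace $V$ by a quotient module, and divide $\Ga$ by a virtually
polycyclic subgroup. After finitely many steps the model is reduced.
\end{proof}

For a model let $S$ be the adjoint group of $\Ls$, let $\pi\colon G\ra S$ be the natural
projection, and put $\De=\pi(\Ga)$. Let $\La$ be a maximal split abelian subalgebra of $\Ls$.
For an $\Ls$-module $V$ denote by
\[
w(V)=\dim V-\dim V^{\La}
\]
the number of non-zero restricted weights, counted with multiplicity. We write $\cd$ for the
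cohomological dimension, and $\vcd$ for the virtual cohomological dimension.

\begin{prop}\label{lower}
Let $(G,X,\Ga)$ be a reduced model. Then $\De$ is discrete in $S$, and $\Ga\cap\ker\pi$ is finitely
generated and virtually abelian. If $S\neq 1$, then
\[
\vcd(\De)\ge w(V)+1.
\]
\end{prop}

\begin{proof}
The adjoint group of $[\Ll,\Ll]$ is $S\times M$ with $M$ compact. It is finitely covered by the
quotient of $G$ by its radical. By a theorem of Auslander \cite[Theorem 8.24]{RAG}, the closure of
the image of a discrete subgroup in this quotient has solvable identity component. In our case the Lie algebra of this
component is an ideal by Zariski density, and hence zero. So the image of $\Ga$ in $S\times M$ is
discrete, and so is $\De$.

Passing to a subgroup of finite index we may assume that $\Ga$, $\De$ and the image of $\Ga$ in
$S\times M$ are torsion-free. Then this image meets $M$ trivially, so that $l(\ga)$ is central in $L$
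for all $\ga$ in $Z=\Ga\cap\ker\pi$. It follows that $[\Ga,Z]\subseteq\Ga\cap U=1$. Hence $Z$ is a discrete
subgroup of the center of $G$, which has finitely many components. We obtain $Z\simeq\Z^c$ for
some $c$, and
\begin{equation}\label{dim}
\dim V=\cd(\Ga)\le c+\cd(\De).
\end{equation}

Let $S\neq1$. The group $[\De,\De]$ is Zariski dense in $S$. By Benoist's theorem \cite{BEN} the
closure of the union of the rays through its Jordan projections has non-empty interior in $\La$.
Hence there is a $\ga\in[\Ga,\Ga]$ such that the Jordan projection $v$ of $\pi(\ga)$ is non-zero and
is not annihilated by any non-zero weight of $V$. Since $\ga\in U\rtimes[L,L]$, its hyperbolic Jordan
component is $g\exp(v)g^{-1}$ for some $g\in G$. By Lemma \ref{coord} the fixed point set of this
component in $X$ is the closed contractible submanifold $gV^{\La}$. The group
$\langle\ga\rangle\times Z\simeq\Z^{c+1}$ preserves it and acts properly discontinuously on it.
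Therefore $c+1\le\dim V^{\La}$, and the claim follows from \eqref{dim}.
\end{proof}

\section{Growth of the semisimple holonomy}

Let $S$ be a connected semisimple Lie group with trivial center and without compact factors, and
let $V$ be a faithful module for its Lie algebra $\Ls$. Choose a Cartan decomposition
$\Ls=\Lk\oplus\Lp$ and an inner product on $V$ for which $\Lk$ consists of skew-symmetric and
$\Lp$ of symmetric operators. For $g\in\GL(V)$ with singular values $\sigma_i(g)$ put
\[
\rho(g)=\sum_i\max(\log\sigma_i(g),0).
\]
This is the logarithm of the operator norm of $g$ on the exterior algebra of $V$. Hence
$\rho(gh)\le\rho(g)+\rho(h)$. Let $\tilde S\le\SL(V)$ be the connected subgroup with Lie algebra
$\Ls$. Its center consists of orthogonal matrices, so that $\rho$ descends to $S$. There it
satisfies $\rho(g^{-1})=\rho(g)$.

The symmetric space of $S$ is $Y=\{gg^t\mid g\in\tilde S\}=\exp(\Lp)$, with action
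$g\cdot y=gyg^t$ and base point $o=1$. The formula $\rho(g\cdot o,h\cdot o)=\rho(g^{-1}h)$
defines an invariant metric on $Y$. Since $\rho(o,e^{2Z})=\frac12\tr|Z|$ for $Z\in\Lp$, it is
bi-Lipschitz equivalent to the Riemannian distance.

\begin{defi}
Let $\De\le S$ be discrete and $\De_T=\{\de\in\De\mid\rho(\de)\le T\}$. Denote by $D(T)$ the
smallest constant such that
\[
\|f*f'\|_2\le D(T)\,\|f\|_2\,\|f'\|_2
\]
for all $f,f'\in\ell^2(\De)$ with $f$ supported in $\De_T$. We say that $\De$ has {\it rapid decay}
in $S$ if $D(T)$ is bounded by a polynomial, and {\it subexponential decay} in $S$ if
$\log D(T)=o(T)$.
\end{defi}

Both properties are independent of $V$, and they pass to subgroups. Rapid decay in $S$ holds if $\De$
is contained in a quasi-isometrically embedded subgroup of $S$ which has Jolissaint's property (RD)
for the word length \cite{JOL}. Examples of groups with (RD) are hyperbolic groups \cite{HAR},
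groups acting properly and cocompactly on CAT(0) cube complexes \cite{CR}, and direct products of
these. Valette \cite{VAL} conjectured (RD) for all cocompact lattices in $S$.

We now return to models. The next lemma provides many points whose orbits under a
sequence of maps grow slowly. We use the product of the Lebesgue measures of the spaces $V_i$.

\begin{lem}\label{slow}
Let $(G,X,\Ga)$ be a model, let $g_1,g_2,\ldots$ be elements of a finite subset of $G$, and put
$h_j=g_j\cdots g_1$ and $h_0=1$. Suppose that on each $V_i$ there is a symmetric operator $v_i$ with
\begin{equation}\label{regular}
\log\bigl\|\bigl(l(h_j)_{\mid V_i}\,e^{-jv_i}\bigr)^{\pm1}\bigr\|=o(j).
\end{equation}
Let $\la$ be the sum of the positive eigenvalues of $v_1,\ldots,v_r$. Then for every $\ep>0$ there
is a $C>0$ such that, for all $k\ge1$,
\[
\vol\{x\in X\mid |h_jx|\le Ce^{\ep j}\text{ for }0\le j\le k\}\ge e^{-k\la}.
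\]
\end{lem}

\begin{proof}
By \eqref{triang} the group $G$ acts on $X_i=V_1\oplus\cdots\oplus V_i$. We prove the claim for $X_i$
by induction, with $\la$ replaced by the sum $\la_i$ of the positive eigenvalues of $v_1,\ldots,v_i$.
The case $i=0$ is trivial.

For the induction step write $v=v_i$, and $l(h_j)=b_je^{jv}$ on $V_i$. Let $d\ge1$ bound the degrees
of the $P_{g_j,i}$. Choose $0<\eta<\ep/2$ smaller than all positive eigenvalues of $v$. Let
$E_k\subseteq X_{i-1}$ be the set given by the induction hypothesis for the exponent $\eta/(2d)$. For
$x'\in E_k$ and $1\le j\le k$ put
\[
u_j=b_j^{-1}P_{g_j,i}(h_{j-1}x').
\]
By \eqref{regular} we have $|u_j|\le C_1e^{\eta j}$, where $C_1$ does not depend on $k$ or $x'$. For
$y\in V_i$ let $y_j$ be the $V_i$-component of $h_j(x',y)$. Then
\[
b_j^{-1}y_j=e^{v}\,b_{j-1}^{-1}y_{j-1}+u_j.
\]
Write $u=u^++u^-$ according to the positive and the non-positive eigenvalues of $v$, and substitute
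$y=z-\sum_{t=1}^k e^{-tv}u_t^+$. We obtain, for $0\le j\le k$,
\[
b_j^{-1}y_j=e^{jv}z+\sum_{t\le j}e^{(j-t)v}u_t^--\sum_{j<t\le k}e^{(j-t)v}u_t^+.
\]
By the choice of $\eta$ both sums are $O(e^{\eta j})$, uniformly in $k$ and $x'$. Take an orthonormal
eigenbasis of $v$ with eigenvalues $\mu_\al$, and let $z$ run through the box
$0\le z_\al\le\min(1,e^{-k\mu_\al})$. There $e^{jv}z$ is bounded for $0\le j\le k$, and hence
$|y_j|\le C_2e^{\ep j}$. The box has volume $e^{-k(\la_i-\la_{i-1})}$. Fubini's theorem finishes
the induction step.
\end{proof}

\begin{thm}\label{growth}
Let $(G,X,\Ga)$ be a reduced model, and define $\rho$ by the tangent module. Then for all $T\ge0$
and all $y\in Y$ we have
\begin{align}
|\De_T| & \le D(T)^2\,e^T,\label{ball}\\
|\{\de\in\De\mid\rho(y,\de\cdot o)\le T\}| & \le D(2T)^2\,e^T.\label{uniform}
\end{align}
\end{thm}

\begin{proof}
We choose the inner product on $V$ such that the image of $L$ is closed under transposition, see
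\cite{MO1}. Let $\Lz$ be the space of symmetric operators in the center of $\Ll$. Every $l(g)$ acts on
$V$ as a product $e^{\zeta(g)}m\tilde g$, where $\zeta\colon G\ra\Lz$ is a homomorphism, $m$ is
orthogonal, and $\tilde g\in\tilde S$ lifts $\pi(g)$. Hence
\begin{equation}\label{center}
\rho(l(g))\le\rho(\pi(g))+\rho(e^{\zeta(g)}),\qquad \det l(g)=e^{\tr\zeta(g)}.
\end{equation}

The finite set $\De_T$ is closed under inverses. So there is a symmetric, finitely supported
probability measure $\mu$ on $\Ga$ whose image $\bar\mu$ is the uniform measure on $\De_T$. Let
$g_1,g_2,\ldots$ be independent with law $\mu$, and $h_j=g_j\cdots g_1$. The multiplicative ergodic
theorem, in the form given in \cite{KAI}, says that almost surely there are symmetric operators $v_i$
satisfying \eqref{regular}. Since $\mu$ is symmetric, the law of large numbers gives
$\zeta(h_j)=o(j)$ almost surely. We also have $\rho(\pi(h_j))\le jT$. Now \eqref{regular} and
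\eqref{center} imply
\[
\la=\lim_{j\ra\infty}\tfrac1j\,\rho(l(h_j))\le T,\qquad \log\det l(h_j)=o(j).
\]

Fix $\ep>0$, and let $B(R)$ be the closed ball of radius $R$ around $0$ in $X=V$. We apply Lemma
\ref{slow}, and map the set obtained there by $h_k$. It follows that there is a constant $C$ such
that, with probability at least $1/2$, we have $h_k\in\Omega_k$ for all $k$, where
\[
\Omega_k=\bigl\{\ga\in\Ga\mid\vol\bigl(\ga B(C)\cap B(Ce^{\ep k})\bigr)\ge C^{-1}e^{-k(T+\ep)}\bigr\}.
\]
By proper discontinuity the number of sets $\ga B(C)$ containing a given point is bounded.
Comparing volumes inside $B(Ce^{\ep k})$ we find, with $n=\dim V$,
\[
|\Omega_k|\le C'e^{k(T+(n+1)\ep)}.
\]
On the other hand $\|\bar\mu\|_2^2=|\De_T|^{-1}$. The Cauchy--Schwarz inequality and the definition
of $D(T)$ give
\[
\frac14\le\bar\mu^{*k}(\pi(\Omega_k))^2\le|\Omega_k|\cdot\|\bar\mu^{*k}\|_2^2
\le|\Omega_k|\left(\frac{D(T)^2}{|\De_T|}\right)^k.
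\]
Taking $k$-th roots, and letting $k\ra\infty$ and then $\ep\ra0$, we obtain \eqref{ball}.

Let $A$ be the set counted in \eqref{uniform}. We may assume that it contains an element $\de_0$. Put
$F=\de_0^{-1}A$. By the triangle inequality both $F^{-1}$ and $F^{-1}F$ are contained in $\De_{2T}$.
Therefore
\[
|F|^2=\|1_{F^{-1}}*1_F\|_1\le|\De_{2T}|^{1/2}\,\|1_{F^{-1}}*1_F\|_2\le|\De_{2T}|^{1/2}\,D(2T)\,|F|.
\]
Together with \eqref{ball} this shows \eqref{uniform}.
\end{proof}

\section{An inequality for Clifford matrices}

We equip the space $M_{q,p}$ of real $(q\times p)$-matrices with the inner product
$\langle a,z\rangle=\tr(az^t)$ and the corresponding norm $|z|$. Let $a$ be a random element of
$M_{q,p}$, all of whose values have operator norm less than $1$. Denote the expectation by $\E$.
We want to compare the quadratic forms
\[
C(z)=\E\,\langle a,z\rangle^2,\qquad H(z)=|z|^2-\E\,\tr(az^taz^t).
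\]
The form $H$ is positive definite, because $\tr(az^taz^t)\le|az^t|^2<|z|^2$ for $z\neq0$.

Choose real symmetric $(d\times d)$-matrices $c_1,\ldots,c_q$ with $c_ic_j+c_jc_i=2\de_{ij}$. They
exist for $d=2^q$. For square matrices of any size put $\tau=\frac1d\tr$. For $z\in M_{q,p}$ let
$\hat z$ be the $(pd\times d)$-matrix consisting of the $p$ blocks
\[
\hat z_\al=\sum_{i=1}^q z_{i\al}c_i,\qquad 1\le\al\le p.
\]
The $(p\times p)$-matrix $R=\E\,a^ta$ satisfies $0\le R<1$. We define $(pd\times pd)$-matrices by
\[
A=\E\,\hat a\hat a^t,\qquad B=(1-R)\otimes 1_d,\qquad J=A+B.
\]
Note that $B$ and $J$ are positive definite.

\begin{lem}\label{cliff}
For all $z\in M_{q,p}$ we have
\begin{align}
\tau(\hat a^t\hat z) & =\langle a,z\rangle,\label{c1}\\
\tau(\hat z^tJ\hat z) & =C(z)+H(z),\label{c2}\\
\E\,\tau(\hat a^tJ^{-1}\hat a) & \le\E\,|a|^2.\label{c3}
\end{align}
\end{lem}

\begin{proof}
With $M=az^t$ we have
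\[
\hat a^t\hat z=\sum_{i,j}M_{ij}c_ic_j=\tr(M)\cdot 1_d+\sum_{i<j}(M_{ij}-M_{ji})\,c_ic_j.
\]
A product of two or four distinct $c_i$ has trace zero, since a cyclic shift changes its sign. So
$1_d$ and the $c_ic_j$ with $i<j$ are orthonormal for the inner product $\tau(x^ty)$. This shows
\eqref{c1}, and also
\[
\tau(\hat z^t\hat a\hat a^t\hat z)=\tr(M)^2+\sum_{i<j}(M_{ij}-M_{ji})^2
=\langle a,z\rangle^2+|az^t|^2-\tr(az^taz^t).
\]
Furthermore $\E\,|az^t|^2=\tr(zRz^t)$ and
\begin{equation}\label{c4}
\tau(\hat z^tB\hat z)=\tr(z(1-R)z^t).
\end{equation}
Taking expectations and adding we obtain \eqref{c2}.

The left hand side of \eqref{c3} is $\tau(J^{-1}A)=p-\tau(J^{-1}B)$. Using \eqref{c4} with $z=a$ we
find $\tau(AB)=\tr(R(1-R))$. Hence
\[
\tau(JB)=\tr(R(1-R))+\tr((1-R)^2)=\tr(1-R)=\tau(B).
\]
The Cauchy--Schwarz inequality for $J^{1/2}B^{1/2}$ and $J^{-1/2}B^{1/2}$ gives
$\tau(B)^2\le\tau(JB)\,\tau(J^{-1}B)$. It follows that
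\[
\tau(J^{-1}B)\ge\tau(B)=p-\E\,|a|^2,
\]
which shows \eqref{c3}.
\end{proof}

\begin{prop}\label{index}
Let $s>0$, and let $W\subseteq M_{q,p}$ be a subspace on which $H\le sC$. Then
\[
\dim W\le(1+s)\,\E\,|a|^2.
\]
\end{prop}

\begin{proof}
The form $C$ is positive definite on $W$, because $H$ is. Let $z_1,\ldots,z_k$ be a basis of $W$ which is
orthonormal for $C$, and consider the random matrix $u=\sum_j\langle a,z_j\rangle z_j$. By \eqref{c1} we have
\[
\E\,\tau(\hat a^t\hat u)=\E\,\langle a,u\rangle=k.
\]
The random variables $\langle a,z_j\rangle$ are orthonormal. So \eqref{c2} gives
\[
\E\,\tau(\hat u^tJ\hat u)=\sum_{j=1}^k\bigl(C(z_j)+H(z_j)\bigr)\le(1+s)k.
\]
Now we apply the Cauchy--Schwarz inequality to the random matrices $J^{-1/2}\hat a$ and
$J^{1/2}\hat u$. By \eqref{c3} it yields $k^2\le(1+s)k\,\E\,|a|^2$.
\end{proof}

\section{Cohomological dimension for orthogonal modules}

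A real $\Ls$-module is called {\it orthogonal} if it carries an invariant non-degenerate symmetric
bilinear form, of any signature. We use the notation from the beginning of section $3$.
No affine action is involved here.

\begin{thm}\label{upper}
Let $V$ be a faithful orthogonal $\Ls$-module, and let $\De\le S$ be discrete and torsion-free.
Suppose that there are constants $\sigma,K>0$ with
\begin{equation}\label{hyp}
|\{\de\in\De\mid\rho(y,\de\cdot o)\le T\}|\le Ke^{\sigma T}
\end{equation}
for all $y\in Y$ and $T\ge0$. Then
\[
\cd(\De)\le\frac{1+\sigma}{2}\,w(V).
\]
\end{thm}

\begin{proof}
Consider the $S$-invariant function
\[
b(x,y)=\frac12\log\det\Bigl(\frac{x+y}{2}\Bigr)
\]
on $Y\times Y$. For $y=e^{2F}$ with $F\in\Lp$ we have $b(o,y)=\frac12\log\det\cosh(F)$. So $b-\rho$ is
bounded. Put $Q=\tanh(F)$ and $P=(1+y)^{-1}=\frac12(1-Q)$. For $Z\in\Lp$ we have
\begin{equation}\label{local}
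b(e^{2Z},y)-b(o,y)=\tfrac12\log\det\bigl(1+P(e^{2Z}-1)\bigr).
\end{equation}
Since $0\le P\le1$, each derivative of the right hand side is bounded near $Z=0$, uniformly in $y$.

Fix $s>\sigma$ and define
\[
\Phi(x)=\sum_{\de\in\De}e^{-s\,b(x,\de\cdot o)},\qquad f=-\log\Phi.
\]
By \eqref{hyp} and \eqref{local} the series converges locally uniformly with all its derivatives.
Summing \eqref{hyp} over shells we also find
\[
\Phi(x)\le K'e^{-(s-\sigma)\rho(x,\De\cdot o)}.
\]
Hence $f$ is a smooth function on the manifold $\De\backslash Y$ which is proper and bounded below.

We estimate the Hessian of $f$. Let $\beta$ be the symmetric operator representing the invariant
form on $V$. Each $Z\in\Lp$ anticommutes with $\beta$. So it interchanges the sum $V_+$ of the
positive eigenspaces of $\beta$ with the sum $V_-$ of the negative ones. The same holds for $Q$,
since $\tanh$ is an odd function. With $p=\dim V_+$ and $q=\dim V_-$ we can write
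\[
Z=\begin{pmatrix}0&z^t\\ z&0\end{pmatrix},\qquad
Q=\begin{pmatrix}0&a^t\\ a&0\end{pmatrix},\qquad a,z\in M_{q,p}.
\]
The operator norm of $a$ is less than $1$. Since $F$ is conjugate to an element of $\La$, the rank
of $Q$ is at most $w(V)$. It follows that
\begin{equation}\label{rank}
|a|^2=\tfrac12\tr(Q^2)\le\tfrac12\,w(V).
\end{equation}
Expanding \eqref{local} along the geodesic $t\mapsto e^{2tZ}$ we obtain the derivatives at $t=0$,
\begin{align*}
b' & =\tr(PZ)=-\langle a,z\rangle,\\
b'' & =2\tr(PZ(1-P)Z)=\tfrac12\tr(Z^2-QZQZ)=|z|^2-\tr(az^taz^t).
\end{align*}

Now let $x\in Y$ and choose $g\in S$ with $g\cdot x=o$. Let $a$ be the random matrix belonging to
$y=g\de\cdot o$, where $\de$ is chosen with probability $e^{-s\,b(x,\de\cdot o)}/\Phi(x)$. Identifying the
tangent space at $x$ with $\Lp$ by means of $g$, the Hessian of $f$ at $x$ is
\[
s\,\E\,b''-s^2\bigl(\E\,(b')^2-(\E\,b')^2\bigr)\ \ge\ s\,\bigl(H(z)-sC(z)\bigr).
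\]
The map $Z\mapsto z$ is injective. By Proposition \ref{index} and \eqref{rank}, the Hessian of $f$ has at
most $(1+s)w(V)/2$ non-positive eigenvalues at every point.

This condition is open in the strong $C^2$-topology, and so is being proper and bounded below. Hence
there is a Morse function on $\De\backslash Y$ with the same properties. By \cite[Theorem 3.5]{MIL} the
aspherical manifold $\De\backslash Y$ has the homotopy type of a CW-complex of dimension at most
$(1+s)w(V)/2$. Letting $s$ tend to $\sigma$ proves the claim.
\end{proof}

For $\sigma=1$ the constant cannot be improved.

\begin{ex}
Let $\De$ be a product of $m$ closed surface groups, embedded as a lattice in $\SO_0(2,1)^m$, and let
$V=(\R^{2,1})^m$. Then \eqref{hyp} holds for every $\sigma>1$, and $\cd(\De)=2m=w(V)$.
\end{ex}

Indeed, $\rho$ is the sum of the $m$ hyperbolic distances, and its balls have volume
$O(T^{m-1}e^T)$ for large $T$. The next example shows that \eqref{hyp} is needed for all $y$, and not
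only for $y=o$.

\begin{ex}\label{cusp}
Let $\mathcal O$ be the ring of integers of a totally imaginary number field of degree $2m\ge4$, and
let $E\le\mathcal O^\times$ be torsion-free of finite index. Embed $\De=\mathcal O\rtimes E$ in
$\SO_0(3,1)^m$ by the maps $z\mapsto uz+a$, and let $V=(\R^{3,1})^m$. Then
$|\De_T|\le e^{T+o(T)}$, but $\cd(\De)=3m-1>2m=w(V)$.
\end{ex}

To see this, suppose that $(a,u)$ moves the base point of the $i$-th hyperbolic space by at most
$T_i$. Then $\bigl|\log|u_i|\bigr|\le T_i$ and $|a_i|^2\le2|u_i|e^{T_i}$. There are polynomially many such
units $u$. Since $\prod|u_i|=1$, each of them leaves $O(e^{T_1+\cdots+T_m})$ choices for $a$.

\section{Crystallographic groups with orthogonal holonomy}

Let $\Ga\le\Aff(N)$ be crystallographic, and let $G=U\rtimes L$ be the identity component of its
Zariski closure. As in Proposition \ref{reduce} we regard $\Ln$ as a module for the non-compact
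semisimple part $\Ls$ of $\Ll$.

\begin{defi}
Let $S$ be a semisimple quotient of $G$ with trivial center and without compact factors. The image
$\De\le S$ of $\Ga\cap G$ is called a {\it semisimple holonomy group} of $\Ga$ if it is discrete and
the kernel of $\Ga\cap G\ra\De$ is virtually polycyclic.
\end{defi}

There are only finitely many such quotients $S$. If $\Ls$ is simple, only one of them is
non-trivial. We can now prove the main result.

\begin{thm}\label{main}
Let $N$ be a connected and simply connected nilpotent Lie group, and let $\Ga\le\Aff(N)$ be
crystallographic. Suppose that
\begin{itemize}
\item[(a)] every irreducible $\Ls$-submodule of $\Ln$ is orthogonal, and
\item[(b)] the semisimple holonomy groups of $\Ga$ have subexponential decay, for instance
rapid decay.
\end{itemize}
Then $\Ga$ is virtually polycyclic.
\end{thm}

\begin{proof}
Consider the reduced model given by Proposition \ref{reduce}, with tangent module $V$ and projection
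$\De\le S$. By Propositions \ref{reduce} and \ref{lower}, $\De$ is a semisimple holonomy group of
$\Ga$. So it is enough to show that $S=1$.

The module $V$ is a quotient of $\Ln$. By (a) and complete reducibility it is orthogonal. By (b) and
Theorem \ref{growth} the estimate \eqref{hyp} holds for every $\sigma>1$, with a constant depending
on $\sigma$. It also holds for a torsion-free subgroup of finite index in $\De$. Theorem \ref{upper}
gives
\[
\vcd(\De)\le w(V).
\]
If $S\neq1$, this contradicts Proposition \ref{lower}.
\end{proof}

For several types of $\Ls$ the first assumption is automatic. They include $\mathfrak{so}(4,3)$
and the split form of $G_2$, both of which act on $\R^7$.

\begin{cor}
Let $\Ga\le\Aff(N)$ be crystallographic and satisfy {\rm (b)}. Suppose that every simple ideal of
$\Ls\otimes\C$ is of type $B_{4k-1}$, $B_{4k}$, $D_{4k}$, $G_2$, $F_4$ or $E_8$. Then $\Ga$ is
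virtually polycyclic.
\end{cor}

\begin{proof}
For these types every complex irreducible module has an invariant non-degenerate symmetric form, and
this passes to tensor products. So the complexification of an irreducible real $\Ls$-module has a
non-zero invariant symmetric form. Then the real module has one as well, and it is non-degenerate by
irreducibility. This shows (a).
\end{proof}

For compact complete flat pseudo-Riemannian manifolds the module $\Ln=\R^{p,q}$ is orthogonal, but its
irreducible summands need not be. In this case we obtain the following result in every signature.

\begin{cor}
Let $\Ga\le\R^{p,q}\rtimes O(p,q)$ be crystallographic with $p+q\ge1$, and suppose that {\rm (b)}
holds. Then $\Ga$ has an infinite normal subgroup consisting of unipotent elements.
\end{cor}

\begin{proof}
The group $\Ga\cap U$ is unipotent, torsion-free and normal in $\Ga$. Assume that it is trivial. Then
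the model $(G,\R^{p,q},\Ga\cap G)$ is reduced, and its tangent module is orthogonal. The proof of
Theorem \ref{main} shows that $S=1$. By Proposition \ref{lower} the group $\Ga$ is virtually abelian, so
that $G$ is abelian. Since $G$ acts faithfully and transitively, and $L$ fixes a point, we have $L=1$.
But then $\Ga\cap U$ has finite index in the infinite group $\Ga$, a contradiction.
\end{proof}

\begin{rem}\label{limits}
We do not know how to remove (a) or (b). Without (a) one can apply Theorem \ref{upper} to
$V\oplus V^*$ and $\sigma>1/2$. This gives only $\vcd(\De)\le\frac32\,w(V)$, which does not contradict
Proposition \ref{lower}. Without (b), even the bound $|\De_T|\le e^{T+o(T)}$ would not be enough for our
argument, as Example \ref{cusp} shows. The proof does allow a small exponential rate for $D(T)$. If
$D(T)=O(e^{\eta T})$, then \eqref{hyp} holds with $\sigma=1+4\eta$. Hence the reduced model of any
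counterexample satisfying (a) must have
\[
\limsup_{T\ra\infty}\frac{\log D(T)}{T}\ge\frac{1}{2\,w(V)}>\frac1{2\dim N}.
\]
\end{rem}

\end{document}
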